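\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Fixed point subgroups in polynomial time]{A polynomial time algorithm for the fixed point subgroup of an automorphism of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in each fixed rank, a basis of the fixed point subgroup of an automorphism of a free group can be computed in polynomial time. The degree of the polynomial must grow with the rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F=F_n$ be the free group with basis $X=\{x_1,\dots,x_n\}$. The {\it fixed point subgroup} and the {\it norm} of an automorphism $\varphi$ of $F$ are
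$$\Fix(\varphi)=\{g\in F\mid \varphi(g)=g\},\qquad \|\varphi\|=\max_i|\varphi(x_i)|.$$

The group $\Fix(\varphi)$ is finitely generated \cite{Ge,Co,GT}, and its rank is at most $n$ by the theorem of Bestvina and Handel \cite{BH}. Cohen and Lustig \cite{CL} computed it for positive automorphisms, and Turner \cite{Tu} for certain irreducible ones. Bogopolski and Maslakova \cite{BM} found an algorithm for all automorphisms, whose number of steps is bounded by a recursive function. Feighn and Handel \cite{FH} gave a second algorithm, and Mutanguha \cite{Mu2} extended computability to endomorphisms. For equalizers of two homomorphisms, even triviality is undecidable, by Carvalho \cite{Ca}.

None of these algorithms for general automorphisms comes with an explicit bound on its running time or on the length of its output. This leaves the following problem.

\medskip
{\bf Problem A.} Can a basis of $\Fix(\varphi)$ be computed in polynomial time?
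\medskip

Our main result solves it in every fixed rank.

\begin{thm}\label{main}
For every $n$ there is a constant $c(n)$ such that, for every automorphism $\varphi$ of $F_n$, the based Stallings graph of $\Fix(\varphi)$ has at most $(2\|\varphi\|)^{c(n)}$ edges. For every $n$ there is an algorithm which, given the words $\varphi(x_1),\dots,\varphi(x_n)$, writes down a basis of $\Fix(\varphi)$ in time polynomial in $\|\varphi\|$.
\end{thm}

If the rank is a part of the input, the answer is negative, because the output can be exponentially long.

\begin{thm}\label{lower}
For all $k,N\geqslant2$ there is an automorphism of $F_{4k}$ of norm at most $N+3$ whose fixed point subgroup is generated by one word of length at least $N^k$. In particular, $c(4k)\geqslant k$.
\end{thm}

Part (2) of the following corollary settles a problem stated as open by Bridson, Riley and Sale \cite{BRS}, who solved it for the hydra groups. The decidability of both problems below was proved in \cite{BMMV}.

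\begin{cor}\label{appl}
{\rm (1)} For fixed $n$, one can decide whether $v=g^{-1}u\varphi(g)$ for some $g\in F_n$, and find such a $g$, in time polynomial in $\|\varphi\|+|u|+|v|$.

{\rm (2)} In every group $F_n\rtimes\mathbb Z$ the conjugacy problem is solvable in polynomial time.
\end{cor}

We do not estimate $c(n)$ from above; the value given by the proof is much larger than the lower bound. We also do not treat non-surjective endomorphisms. Section~3 outlines the proof and indicates the sources of the ideas.

\section{Preliminaries}

{\bf A. Small numbers.} Fix $n$, and let $N\geqslant\max(2,\|\varphi\|)$. A number is {\it bounded} if it is at most a constant depending only on $n$. It is {\it small} if it is at most $N^c$ with $c$ bounded. Two points are {\it near} if their distance is small. If small numbers occur in the hypothesis of a statement, the exponents in its conclusion may depend on those in its hypothesis.

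We often use {\it gaps}. Given boundedly many numbers, a bounded $c$ and a small $R$, there is a small $R'\geqslant R$ such that none of the numbers lies strictly between $R'$ and $R'^{\,c}$.

\begin{lem}\label{inverse}
The norm $\|\varphi^{-1}\|$ is small.
\end{lem}

{\it Proof.} In rank at least $3$, the least norm of a representative of $[\varphi]^{-1}$ is polynomially bounded in terms of $\|\varphi\|$. This is deduced in \cite{LSV} from \cite[Theorem 24]{AKB}. Apply it to $\psi=\varphi*{\rm id}$ on $F*F(y,z)$. For some $g$, the automorphism $w\mapsto g\psi^{-1}(w)g^{-1}$ has small norm. One of $gyg^{-1}$, $gzg^{-1}$ has length $2|g|+1$. So $|g|$ is small, and the claim follows. \hfill$\Box$

\medskip
From now on $N\geqslant\|\varphi^{-1}\|$ as well.

\medskip
{\bf B. The mapping torus.} Let $T$ be the Cayley tree of $F$. Let $G=F\rtimes\langle t\rangle$, where $tgt^{-1}=\varphi(g)$. The element $gt^k$ has {\it height} $k$. It acts on $T^0=F$ by $x\mapsto g\varphi^k(x)$, and it acts on $\partial F$. Elements of height one are $N$-bi-Lipschitz. We say that $x$ is {\it almost fixed} by $s$ if $sx$ is near $x$. The centralizer of $s$ in $F$ is denoted by $C(s)$.

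\begin{lem}\label{coarse}
Let $s$ have height $\pm1$. Let $H$ be the convex hull of a subset $Z$ of $T^0\cup\partial F$, and let $H'$ be the convex hull of $sZ$. Then $s$ maps the vertices of $H$ into the $N^2$-neighborhood of $H'$. It maps the projection of a vertex $x$ to $H$ within $N^2$ of the projection of $sx$ to $H'$. In particular, $s$ preserves medians up to $N^2$.
\end{lem}

{\it Proof.} The $s^{-1}$-image of $[s\xi,s\eta]$ is a chain from $\xi$ to $\eta$ with steps at most $N$. It passes within $N$ of each vertex of $[\xi,\eta]$, which gives the first claim. So the image $y$ of the projection of $x$ lies within $N^2$ of $H'$ and of every $[sx,\xi]$ with $\xi\in sZ$. One of these distances equals the distance from $y$ to the projection of $sx$. \hfill$\Box$

\medskip
The same holds, with small errors, for any quasi-isometry of trees with small constants. We call such a map a {\it small quasi-isometry}.

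\medskip
{\bf C. Subgroups.} Let $B\neq1$ be a subgroup of rank at most $n$, with minimal subtree $T_B\subseteq T$. We call $B$ {\it small} if the number of edges of $B\backslash T_B$ is small.

Suppose that $B$ is small and is normalized by an element $s$ of height one. Choose a basis of $B$ from a maximal tree in $B\backslash T_B$. An orbit map $b\mapsto bx_0$ is then a small quasi-isometry from the Cayley tree of $B$ to $T_B$. Some element of $Bs$ almost fixes $x_0$, and conjugation by it is an automorphism of $B$ of small norm. The orbit map and the projection $T\to T_B$ commute with all elements of $Bs$ up to small errors. So estimates known in the rank of $B$ apply to projections to $T_B$. We call this {\it passing to $B$}.

\begin{lem}\label{chain}
If a path starting at $x$ lies in a small neighborhood of the union of a small number of $B$-orbits, then it lies in a small neighborhood of $Bx$.
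\end{lem}

{\it Proof.} Its image in $B\backslash T$ is connected and is covered by a small number of balls of small radius. \hfill$\Box$

\begin{lem}\label{factor}
Let $V\leqslant F$ have rank at most $n$ and be normalized by an element $s$ of height one which almost fixes $x$. Let $R$ be small. Then $s$ normalizes a free factor $V'$ of $V$ with the following properties. The Stallings graph of $V'$ based at $x$ is small. A path from $x$ which lies in the $R$-neighborhood of $Vx$ lies in the $R$-neighborhood of $V'x$, and if it ends in $Vx$, then it ends in $V'x$.
\end{lem}

{\it Proof.} Let $V_r$ be the fundamental group of the ball of radius $r$ about $x$ in $V\backslash T$. It is a free factor of $V$. Its based Stallings graph has rank at most $n$ and radius at most $r$, hence at most $3n(2r+1)$ edges. It is generated by elements moving $x$ by at most $2r+1$. Hence $sV_rs^{-1}\leqslant V_{r'}$ for $r'=N(2r+1)+2d(x,sx)$.

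The groups $V_r$ increase at most $n$ times, so $V_r=V_{r'}$ for some small $r\geqslant R$. Then $sV_rs^{-1}\leqslant V_r$ are free factors of $V$ of the same rank, so they are equal. Take $V'=V_r$. \hfill$\Box$

\medskip
{\bf D. Splittings and train tracks.} Let $n\geqslant2$. A {\it splitting} is a nontrivial minimal simplicial $F$-tree $S$, without inversions, with trivial edge stabilizers and without vertices of valence two. It has at most $3n$ orbits of edges. A vertex $v$ is {\it trivial} if its stabilizer $A_v$ is trivial. The nontrivial groups $A_v$ have rank less than $n$ and form a free factor system. Strictly increasing chains of free factor systems have bounded length.

We regard the ends of $S$ as a dense subset of $\partial F$. The edges of $S$ define partitions of $\partial F$, and these determine $S$. The splitting is {\it invariant} if the action of $F$ extends to $G$.

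We use the theorem of Bestvina and Handel \cite[Section 1]{BH} in its relative form; see \cite{CT}, \cite{Ly} and \cite[Appendix A]{Mu1}. Vertices of valence two are removed there by valence-two homotopies.

\begin{thm}\label{tt}
Let $\mathcal A$ be a maximal proper $\varphi$-invariant free factor system, possibly empty. There are a splitting $S$ with vertex groups $\mathcal A$ and a map $f:S\to S$ with the following properties. It satisfies $f(gz)=\varphi(g)f(z)$ and sends vertices to vertices. Its transition matrix is irreducible, and every $f^k$ is injective on every edge.
\end{thm}

We call $f$ and its bounded powers {\it train track maps}. For $s=gt^k$ with $k\geqslant0$ and $z\in S$, write $sz=gf^k(z)$. The map $f$ permutes the nontrivial vertices. Let $\lambda$ be the Perron--Frobenius eigenvalue. If $\lambda=1$, then $f$ is an automorphism of $S$, so $S$ is invariant. This is the {\it isometric case}, and we give the edges length $1$.

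Suppose that $\lambda>1$, the {\it expanding case}. Give $S$ the metric in which $f$ stretches each edge by $\lambda$ and the shortest edge has length $1$. A turn is {\it illegal} if some power of $f$ makes it degenerate. A path without illegal turns is {\it legal}. Applying $f$ and tightening does not increase the number of illegal turns.

Some $f^j(E)$ contains two translates of an oriented edge. So some $g\in F$ has an axis all of whose turns occur in iterated images of edges. The growth of $g$ gives $\lambda\leqslant N$. Irreducibility gives
$$\lambda^{3n}\geqslant2,\qquad \vol:=\vol(F\backslash S)\leqslant3n\lambda^{3n}.$$

The bounded cancellation constant of $f$ is at most $\lambda\vol$. This is \cite[Lemma 3.1]{BFH97}, applied after blowing up the nontrivial vertices to free trees of arbitrarily small covolume. Put $\kappa=\lambda\vol/(\lambda-1)$. Summing a geometric series, we get:
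\begin{equation}\label{bcc}
\text{if } z\in[a,b], \text{ then } f^jz \text{ lies within } \kappa\lambda^j \text{ of } [f^ja,f^jb].
\end{equation}

Let $T_\infty$ be the $\mathbb R$-tree defined by the pseudometric $\lim\lambda^{-j}d(f^ja,f^jb)$, and let $\pi:S\to T_\infty$ be the quotient map; see \cite[Section II]{GJLL}. It is $1$-Lipschitz and isometric on legal paths, and $\pi[a,b]$ lies within $\kappa$ of $[\pi a,\pi b]$. An element $s$ of height one acts on $T_\infty$ as a homothety of ratio $\lambda$. It has a unique fixed point $q_s$ in the completion.

Arc stabilizers in $F$ are trivial. Indeed, suppose that $g\neq1$ fixes an arc $[\pi a,\pi b]$. Applying a power of $f$, we may assume that the arc is longer than $2\kappa$. Then each $g^i[a,b]$ shares an edge with $[a,b]$, which is impossible. By the theorem of Gaboriau and Levitt (\cite{GL}, \cite[Theorem II.2]{GJLL}), point stabilizers in a nontrivial action of $F_n$ on an $\mathbb R$-tree with trivial arc stabilizers have rank less than $n$.

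\section{Sketch of the proof}

{\bf A.} The algorithm explores the graph of Goldstein and Turner \cite{GT}, as in \cite{CL,Tu,BM}. The difficulty in those papers is to know when to stop. We prove in advance that a polynomial number of steps is enough. Train tracks occur only in the proof of this bound, and the algorithm never constructs one.

{\bf B.} In Sections 4 and 5 we show that a bounded power of $\varphi$ has a train track map at polynomial distance from $T$. In the expanding case we move along the axis of $\varphi$ until long legal paths first become visible in $T$. This is modelled on the contraction arguments of Algom-Kfir \cite{AK} and of Bestvina and Feighn \cite{BF}. Very long edges give an invariant splitting, an idea of Clay, Mangahas and Pettet \cite{CMP}. Invariant splittings are then shortened by folds.

{\bf C.} In Section 6 we show that an illegal turn which survives for a polynomial time belongs to a periodic Nielsen path. This is a quantitative form of \cite[Lemma 4.2.5]{BFH00} and \cite[Section 10]{BM}.

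{\bf D.} In Section 7 we prove three estimates by induction on the rank, passing to point stabilizers as in \cite{GJLL}. The first is a weak form of the corridor estimate of Bridson and Groves \cite{BG}, but it is uniform in $\varphi$. The third reduces Theorem \ref{main} to automorphisms of finite order. These are treated in Section 8 by an argument suggested by Guirardel's core \cite{Gu}.

\section{Placements}

\begin{defn}
A {\it placement} of a train track map $f:S\to S$ is an $F$-equivariant map $p$ from the unoriented edges of $S$ to $T^0$ such that $p(E')$ is near $t\,p(E)$ whenever $E'\subseteq f(E)$. Let $Y_v\subseteq T$ be the convex hull of the points $p(E)$, where $E$ runs over the edges at $v$. The placement is {\it small} if every graph $A_v\backslash Y_v$ has a small number of edges.
\end{defn}

A placement of $f$ is also a placement of its bounded powers. For a segment $\tau=[a,b]$ in $S$, let $\tau^+$ be the set of ends $\xi$ of $S$ with $b\in[a,\xi)$. Define $\tau^-$ symmetrically.

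\begin{lem}\label{place1}
Every invariant splitting has a placement.
\end{lem}

{\it Proof.} The stabilizer of an edge $E$ in $G$ is generated by an element $s$ of bounded positive height $k$. The sets $E^\pm$ have disjoint closures in $\partial F$, and every vertex of $T$ lies in the hull of one of them. Let $Z$ be the intersection of the two hulls, or the edge joining them if they are disjoint. It is a finite tree, and $s$ maps it into a small neighborhood of itself.

Let $u(z)$ be the projection of $sz$ to $Z$. Either $u$ fixes a vertex, or there are two adjacent vertices each of which $u$ moves towards the other. Since $u$ has a small Lipschitz constant, in both cases $s$ almost fixes a vertex $z$. Put $p(t^iE)=t^iz$ for $0\leqslant i<k$, extend equivariantly, and do this for each $G$-orbit of edges. \hfill$\Box$

\begin{lem}\label{place2}
In the expanding case of Theorem \ref{tt}, the map $f$ has a placement after the action of $F$ on $S$ is twisted by a suitable power of $\varphi$.
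\end{lem}

{\it Proof.} For $k\in\mathbb Z$, let $w_k(\tau)$ be the distance in $T$ between the hulls of $\varphi^k(\tau^-)$ and $\varphi^k(\tau^+)$. If it is positive, let $\beta_k(\tau)$ be the segment joining the hulls. If $\sigma\subseteq\tau$ and $w_k(\sigma)>0$, then $\beta_k(\sigma)\subseteq\beta_k(\tau)$.

Put $\ell=2\kappa+2\vol$. For a legal segment $\tau$ of length at least $\ell$, let $\tau^\circ$ be obtained by removing $\kappa$ from both ends. By (\ref{bcc}),
\begin{equation}\label{incl}
\varphi^j(\tau^\pm)\subseteq(f^j\tau^\circ)^\pm\qquad(j\geqslant0).
\end{equation}
Together with Lemma \ref{coarse}, this gives
\begin{equation}\label{width}
w_k(f^j\tau^\circ)\leqslant w_{k+j}(\tau),\qquad w_{k+1}(\tau)\leqslant Nw_k(\tau)+2N^2.
\end{equation}
Call $k$ {\it good} if $w_k(\tau)>0$ for all legal $\tau$ of length at least $\ell$.

\smallskip
{\it All large $k$ are good.} An equivariant map $T\to S$ has some finite cancellation constant $M$. So $w_0(\sigma)>0$ for every segment $\sigma$ longer than $2M$. Apply this to $\sigma=f^k\tau^\circ$ and use (\ref{width}).

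\smallskip
{\it For large $j$, the number $-j$ is not good.} Fix $\tau$. The path $f^j\tau^\circ$ contains $r_j$ subsegments of length $\ell$, any two separated by a vertex, where $r_j\to\infty$. If $\sigma_1$ precedes $\sigma_2$ among them, then $\sigma_1^-\subseteq\sigma_2^-$ and $\sigma_1^+\cap\sigma_2^-\neq\varnothing$. Hence, if $-j$ is good, $\beta_{-j}(\sigma_1)$ and $\beta_{-j}(\sigma_2)$ have no common edge. This gives $r_j\leqslant w_{-j}(f^j\tau^\circ)\leqslant w_0(\tau)$, which fails for large $j$.

\smallskip
Choose a good $k$ such that $k-1$ is not good, and a legal $\tau$ of length at least $\ell$ with $w_{k-1}(\tau)=0$. The path $\tau^\circ$ contains an edge. So each edge $E$ has a translate in $f^j\tau^\circ$ for some $j\leqslant3n$. By (\ref{width}), $w_k(f^iE)$ is small for every edge $E$ and every bounded $i$.

Choose a bounded $m$ with $\lambda^m\geqslant\ell+2\kappa$, and choose $p(E)$ in $\beta_k(f^mE)$. We can do this so that $p(gE)=\varphi^{k+m}(g)p(E)$. After twisting the action on $S$ by $\varphi^{-k-m}$, the map $p$ is equivariant.

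Let $E'\subseteq f(E)$. Then $p(E')\in\beta_k(f^{m+1}E)$. By Lemma \ref{coarse}, $t\,p(E)$ is near $\beta_{k+1}(f^mE)$. These two segments have small length. By (\ref{incl}), both contain $\beta_k\bigl(f((f^mE)^\circ)\bigr)$. So $p(E')$ is near $t\,p(E)$. \hfill$\Box$

\begin{lem}\label{trivial}
In Lemma \ref{place2}, the tree $Y_v$ is small for every trivial vertex $v$.
\end{lem}

{\it Proof.} Call a turn {\it taken} if it occurs in a translate of some $f^j(E)$. We claim that the taken turns at $v$ connect all edges at $v$.

Join two edges of $S$ if they form a taken turn or share a nontrivial vertex. The resulting classes span subtrees, which we call blocks, and $f$ maps blocks into blocks. Different blocks meet only at trivial vertices. If the claim fails, there is more than one block. The stabilizers of the blocks then form a proper $\varphi$-invariant free factor system which carries $\mathcal A$. It also carries an element whose axis has only taken turns. This contradicts the maximality of $\mathcal A$.

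A turn at a trivial vertex in $f^j(E)$ either occurs in the image of an edge, or is the image of a turn at a trivial vertex in $f^{j-1}(E)$. There are boundedly many orbits of turns at trivial vertices. So each taken turn at $v$ occurs in a translate of $f^j(E)$ with bounded $j$. Its two edges are therefore placed near each other. Since $v$ has bounded valence, the lemma follows. \hfill$\Box$

\section{Small placements}

Given a placement, let $\widehat S$ be the tree obtained from $S$ by replacing each vertex $v$ by a copy of $Y_v$, with each edge $E$ attached at $p(E)$. This is a free minimal $F$-tree. Collapsing each $E$ to $p(E)$ gives an equivariant $1$-Lipschitz map $\widehat S\to T$.

\begin{lem}\label{long}
Consider the map from Theorem \ref{tt}, with the placement from Section 4. Either this placement is small, or there is an invariant splitting with small vertex groups.
\end{lem}

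{\it Proof.} Cut each $Y_v$ into {\it pieces} at its branch points and at the points $p(E)$. There are boundedly many orbits of pieces. A piece of $Y_v$ divides the edges at $v$ into two classes. So it defines a partition of the edges of $S$ and of the ends of $S$.

Let $R$ be the error in the definition of the placement. Using a gap, choose a small $L\geqslant4(R+N^2)$ such that no piece has length in $[L/2N,L)$. In the expanding case, take $L$ larger than the diameters in Lemma \ref{trivial}. Call a piece {\it long} if its length is at least $L$. If there is no long piece, the placement is small.

Let $\varepsilon'\subseteq Y_{v'}$ be long. The edges of any path $f(E)$ are placed within $2R$ of each other, so $f(E)$ lies on one side of $\varepsilon'$. This gives a partition of the edges $E$ of $S$. On the ends, it induces the $t^{-1}$-image of the partition defined by $\varepsilon'$.

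Let $v$ be a vertex at which both classes occur. Then $f(v)=v'$. The element $t$ maps the points $p(E)$ of the two classes at $v$ to within $R$ of opposite sides of $\varepsilon'$. By Lemma \ref{coarse}, the hulls of these two sets of points are at distance at least $(L-2R-2N^2)/N\geqslant L/2N$. The segment joining them is a piece $\varepsilon$ of $Y_v$, so it is long.

In the expanding case this forces $v$ to be nontrivial. In either case $v$ is therefore determined by $f(v)=v'$. Hence $t^{-1}$ maps the partition defined by $\varepsilon'$ to the partition defined by $\varepsilon$. As there are finitely many orbits of these partitions, $G$ permutes them.

Collapse everything in $\widehat S$ except the long pieces, and erase the vertices of valence two. The result is an invariant splitting. Each of its vertex groups acts with small quotient on a subtree of $\widehat S$, and hence on the image of that subtree in $T$. So the vertex groups are small. \hfill$\Box$

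\medskip
Call an invariant splitting {\it pure} if $G$ acts trivially on the oriented edges of $F\backslash S$. Every invariant splitting is pure for a bounded power of $\varphi$. In a pure splitting, each edge $E$ is fixed by a unique element $s_E$ of height one. The same holds for each trivial vertex $v$, and we denote that element by $s_v$.

\begin{lem}\label{fold}
Suppose that there is a pure splitting with small vertex groups. Then there is a pure splitting with a small placement, or a pure splitting with small vertex groups which form a strictly larger free factor system.
\end{lem}

{\it Proof.} Choose a small $R\geqslant N^2$ which bounds the sizes of the vertex groups, and such that each $s_v$ moves some vertex of $T$ by at most $R$. This is possible by Lemma \ref{place1}.

Consider all pairs $(S,q)$ of the following kind. The splitting $S$ is pure and has the given vertex groups. The map $q$ is $F$-equivariant. It assigns to a nontrivial vertex $v$ the tree $T_{A_v}$, and to a trivial vertex $v$ a vertex of $T$ moved by $s_v$ by at most $R$. For an edge $E=[v,v']$, put $\ell(E)=d(q(v),q(v'))$. Choose a pair which minimizes the sum $\Phi$ of $\ell(E)$ over the orbits of edges. Using a gap, choose a small $R'\geqslant R$ such that no $\ell(E)$ lies between $R'$ and $L=(nNR')^{10}$. Call $E$ {\it short} if $\ell(E)\leqslant R'$.

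\smallskip
{\it Case 1. All edges are short.} Choose $p(E)$ equivariantly within $R'$ of both $q(v)$ and $q(v')$. The intersection $q(v)\cap q(v')$ has at most $R^2$ vertices, since $A_v\cap A_{v'}=1$. So any two vertices near both $q(v)$ and $q(v')$ are near each other. This applies to $p(E)$ and $s_Ep(E)$. Hence $p$ is a placement, and it is small.

\smallskip
{\it Case 2. Some edge is not short.} Collapse the short edges to get a pure splitting $S'$. Its vertex groups are small, since each acts with small quotient on a connected union of sets $q(v)$ and of short segments joining them. If they form a larger system, we are done. Suppose that they do not. We will contradict the choice of $(S,q)$.

Each collapsed subtree contains at most one nontrivial vertex. Give it the set $q(v)$ of that vertex if there is one, and of any of its vertices otherwise. This changes each remaining $\ell(E)$ by at most $6nR'$. So all edges of $S'$ satisfy $\ell(E)\geqslant L/2$, and $\Phi$ has grown by at most $18n^2R'$.

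For $E=[v,v']$, let $\beta(E)$ be the segment from $q(v)$ to $q(v')$. We note:
\begin{equation}\label{ends}
\begin{gathered}
\text{an element $u$ of height one maps the endpoints of $\beta(E)$}\\
\text{to within $R$ of those of $\beta(uE)$.}
\end{gathered}
\end{equation}
At a trivial vertex this is the condition on $q$. At a nontrivial vertex it follows from Lemma \ref{coarse}, because the endpoint is the projection of the other endpoint and $\ell(uE)>R$.

There are distinct edges $E_1,E_2$ at some vertex $v$ such that $\beta(E_1)$ and $\beta(E_2)$ share an initial segment of length at least $L/6$. Otherwise the middle parts of the segments $\beta(E)$ would survive tightening along any reduced path in $S'$. Every element hyperbolic in $S'$ would then have translation length at least $L/6$ in $T$. But one of the $x_i$ or $x_ix_j$ is hyperbolic in $S'$, by Serre's lemma.

Write $\beta(E_i)=[a,b_i]$. Let $m$ be the median of $a,b_1,b_2$, and put $e=d(a,m)\geqslant L/6$. Let $s=s_{E_1}$. By purity, $sE_2=gE_2$ for some $g\in A_v$. By (\ref{ends}) and Lemma \ref{coarse}, the median of $a,b_1,gb_2$ is at distance at least $e/N-N^2-2R>0$ from $a$. So $\beta(gE_2)$ also starts at $a$. Thus $ga=a$ and $g=1$.

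Hence $s$ fixes $E_1$ and $E_2$, and it moves each of $a,b_1,b_2$ by at most $R$. If $m$ is farther than $R$ from these three points, then $m$ is also the median of their images, so $d(m,sm)\leqslant N^2\leqslant R$. In every case there is a vertex $m'$ within $R$ of $m$ with $d(m',sm')\leqslant R$.

The oriented edges $E_1,E_2$ lie in different $A_v$-orbits, since $A_v$ acts freely on $T$. Detach them from $v$ and attach them to a new vertex $w$, joined to $v$ by a new edge. Do this equivariantly, and put $q(w)=m'$. The new splitting is pure and has the same vertex groups.

The new edge contributes at most $e+R$ to $\Phi$, and each of $E_1,E_2$ loses at least $e-R$. If $E_2$ is a translate of the inverse of $E_1$, then $e<\ell(E_1)/2$ because $F$ acts freely on $T$, and this edge loses $e-R$ at both ends. If $v$ now has valence two, erase it; this does not increase $\Phi$. So $\Phi$ has decreased by at least $e-3R>18n^2R'$, a contradiction. \hfill$\Box$

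\medskip
Lemma \ref{long} and boundedly many applications of Lemma \ref{fold} give the following theorem.

\begin{thm}\label{model}
Let $n\geqslant2$. Some bounded power of $\varphi$ has a train track map $f:S\to S$ with a small placement, where either $S$ is a pure invariant splitting, or $f$ is expanding and preserves the $F$-orbit of every nontrivial vertex.
\end{thm}

In this situation $F\backslash\widehat S$ is small. A maximal tree in it gives a basis of $F$ consisting of words of small length. By Lemma \ref{inverse}, the map $\widehat S\to T$ is a small quasi-isometry.

For $x\in T^0$, choose equivariantly an oriented edge $E_x$ with $p(E_x)=x$, and let $h(x)$ be its initial vertex. Let $\delta_v(x,y)$ be the distance between the projections of $x$ and $y$ to $T_{A_v}$, or $0$ if $v$ is trivial. Comparing geodesics in $\widehat S$ and in $T$, we obtain the following properties.

\begin{enumerate}
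\item[(P1)] If $p(E)$ is near $p(E')$, then $E$ is near $E'$, and all edges between them are placed near $p(E)$. In particular, $h$ maps near points to near points, and $h(sx)$ is near $s\,h(x)$ for $s$ of height one.
\item[(P2)] There is a path from $x$ to $y$ in $T$ which runs successively through the trees $Y_v$, $v\in[hx,hy]$, passing between them at the points $p(E)$. Its length in $Y_v$ is at most a small multiple of $1+\delta_v(x,y)$. If $v\notin[hx,hy]$, then $\delta_v(x,y)$ is small.
\end{enumerate}

\section{Illegal turns which survive}

In this section $f$ is expanding.

\begin{lem}\label{nielsen}
Let $L$ be small. There are a small integer $K_1$ and a set $P\subseteq S$ with the following properties.
\begin{enumerate}
\item[(a)] The set $P$ is invariant under $F$ and $f$, contains the nontrivial vertices, and consists of a small number of $F$-orbits. For each $o\in P$ there is $1\leqslant r\leqslant K_1$ with $f^ro\in Fo$. Distinct points of $P\cup S^0$ are at distance at least $\eta=\lambda^{-5K_1^2}$.
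\item[(b)] Let $K\geqslant K_1$. Suppose that each path $[f^jz,f^jz']$, $0\leqslant j\leqslant K$, has length at most $L$ and exactly one illegal turn. Then there are $o,o'\in P$ with $\pi o=\pi o'$ which lie within $(L+\kappa)\lambda^{K_1-K}$ of $f^{K_1}z$ and $f^{K_1}z'$, respectively.
\end{enumerate}
\end{lem}

{\it Proof.} Let $m$ be minimal with $\lambda^m>L+\vol$.

\smallskip
{\it Step 1. Counting paths.} There is a small $B$ such that, for all $A\geqslant1$, the paths $f^j(E)$ with $j\leqslant A$ contain at most $AB$ orbits of edge paths of length at most $L+\vol$. For $j\leqslant m$ this is clear, since $\lambda^m$ is small. For $j>m$, such a path lies in the $f^m$-image of a subpath of $f^{j-m}(E)$ with at most two edges. The turn in this subpath is the image of a turn in some $f(E')$ under one of at most $A$ powers of $f$. This proves the bound.

\smallskip
{\it Step 2. A repetition.} Take $z,z'$ as in (b). The illegal turn divides $[f^jz,f^jz']$ into two legal halves, and we call its vertex the {\it tip}. Each half at time $j+1$ is a terminal part of the image of the half at time $j$. Let $H_j$ be the least edge path containing $[f^jz,f^jz']$.

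An interior vertex of a half {\it lasts $A$ steps} if its next $A$ images are interior vertices of the corresponding halves. If no vertex on one side lasts $A$ steps, then after $A$ steps that half of $H_j$ lies in the $f^A$-image of an edge.

An oriented edge forms an illegal turn with at most one oriented edge from each orbit. Put
$$W(A,A')=\max(A,A')+6nAA'B^2.$$
Consider a time interval of length $W(A,A')$ in which no vertex lasts $A$ steps on one side, or $A'$ steps on the other. By Step 1, it contains times $i<j$ with $H_j=gH_i$ for some $g\in F$, where the orientations agree and both paths are among those counted.

Put $A_1=W(m,m)$, $A_2=W(m,A_1)$ and $K_1=W(A_2,A_2)$. If no vertex lasts $A_2$ steps during the first $K_1$ steps, we have a repetition. Otherwise, replace the endpoint on that side by such a vertex and restrict attention to those $A_2$ steps. On this side no vertex now lasts $m$ steps, since it would end up farther than $L$ from the endpoint. If no vertex on the other side lasts $A_1$ steps, we have a repetition. Otherwise, replace the other endpoint too, and find a repetition within those $A_1$ steps.

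\smallskip
{\it Step 3. A Nielsen path.} We have found $H_j=gH_i$ with $i<j\leqslant K_1$, possibly for shortened paths. The map $u=g^{-1}f^{j-i}$ stretches each end edge of $H_i$ over itself, preserving orientation. So it fixes points $a,a'$ in these edges. It induces a homothety of $T_\infty$ with a unique fixed point, so $\pi a=\pi a'$.

Thus $a$ and $a'$ are equidistant from the tip, at distance at most $\kappa$. They differ from the tip, since otherwise $u$ would fix both directions of an illegal turn. The map $u$ fixes the directions at $a$ and $a'$ which point into $[a,a']$.

Take any legal extensions of the two halves of $[a,a']$ beyond $a$ and $a'$. Their $\pi$-images have only $\pi a$ in common. Otherwise powers of $u$ would give reduced paths through $[a,a']$ whose $\pi$-images backtrack by more than $\kappa$. In particular, $H_i$ determines $a$ and $a'$.

Let $P$ consist of the nontrivial vertices and of all translates of $f$-iterates of the points $a,a'$ obtained in this way. By Step 1 it has a small number of orbits, and its periods are at most $K_1$.

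Two $F$-orbits of points of $S$ realize at most five distances less than $1$. Let two points of $P\cup S^0$ lie on one edge at distance $e>0$. Their $f^j$-images are at distance $\lambda^je$ and represent at most $K_1^2$ pairs of orbits. So $\lambda^{5K_1^2}e\geqslant1$. This proves (a).

\smallskip
{\it Step 4. The estimate.} Return to the original points $z,z'$. Let $\delta$ and $\delta'$ be the signed distances from $a$ to $f^iz$ and from $a'$ to $f^iz'$, counted positive away from the tip. The $\pi$-images of $f^iz$ and $f^iz'$ are at distance at most $L\lambda^{i-K}$. By Step 3, this distance is at least $\max(\delta,\delta',|\delta-\delta'|)$.

If $\delta$ or $\delta'$ is positive, this gives $|\delta|,|\delta'|\leqslant L\lambda^{i-K}$. If neither is, then $f^Kz$ and $f^Kz'$ lie on the two halves of $[f^{K-i}a,f^{K-i}a']$, because the path between them still has an illegal turn. These halves have length at most $\kappa$, so $|\delta|,|\delta'|\leqslant\kappa\lambda^{i-K}$. Take $o=f^{K_1-i}a$ and $o'=f^{K_1-i}a'$. \hfill$\Box$

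\begin{lem}\label{loop}
There is a small $K_2$ with the following property. If the translation length of $g\in F$ is small in $S$ and less than $\lambda^{-K_2}$ in $T_\infty$, then $g$ is elliptic in $T_\infty$.
\end{lem}

{\it Proof.} We may assume that $g$ is hyperbolic in $S$. For $j\leqslant K_2$, the translation length of $\varphi^j(g)$ in $T_\infty$ is less than $1$. By (\ref{bcc}), its axis in $S$ has no legal segment of length $2\kappa+1$.

Apply Lemma \ref{nielsen} with $L=4\kappa+2$, and take a small $K$ for which the error in (b) is less than $\eta/2$. The number of illegal turns per period of the axis is small, positive and nonincreasing in $j$. So, for a suitable small $K_2$, it is constant during some $K$ consecutive steps. During these steps, each maximal legal segment of an axis lies in the image of the corresponding segment of the previous axis.

In each maximal legal segment of the first of these axes, choose a point whose images stay in the interiors of the corresponding segments. Make the choice periodically along the axis. Consecutive points satisfy (b). After $K_1$ steps, each of them is within $\eta/2$ of a unique point of $P$, and all these points have the same $\pi$-image. This image is fixed by some $\varphi^j(g)$. Hence $g$ is elliptic in $T_\infty$. \hfill$\Box$

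\begin{lem}\label{gap}
There is a small $K_3$ with the following property. Let $s$ have height one, and let $g\in F$ and $o\in S$ be such that $so$ and $go$ are near $o$. If $d(q_s,gq_s)\leqslant\lambda^{-K_3}$, then $gq_s=q_s$.
\end{lem}

{\it Proof.} Assume $g\neq1$ and put $g'=sgs^{-1}$. Then $g'o$ is near $o$, and $d(q_s,g'q_s)=\lambda\,d(q_s,gq_s)$. By Lemma \ref{loop}, the elements $g$, $g'$ and $gg'$ are elliptic in $T_\infty$. So $g$ and $g'$ have a common fixed point. Since arc stabilizers are trivial, $g$ has a unique fixed point $q$, and that of $g'$ is $sq$. Thus $sq=q$, and $q=q_s$. \hfill$\Box$

\section{Three estimates}

\begin{thm}\label{three}
There is a bounded integer $Q=Q(n)\geqslant1$ such that the following holds, where $s,s_1,s_2\in G$ have height one.
\begin{enumerate}
\item[(A)] Let $k$ be small. Let $y_0,\dots,y_k$ and $z_0,\dots,z_k$ be vertices of $T$, with $y_{j+1}$ near $sy_j$ and $z_{j+1}$ near $sz_j$. If $y_j$ is near $z_j$ for $j=0$ and $j=k$, then this holds for all $j$.
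\item[(B)] There is a small $k_0$ with the following property. Let $y_i$ be almost fixed by $s_i$ for $i=1,2$. If $y_1$ is near $y_2$, and also near $s_1^ks_2^{-k}y_2$ for some $k\geqslant k_0$, then $s_1^Q=s_2^Q$.
\item[(C)] If $x$ and $y$ are almost fixed by $s$, then $[x,y]$ lies in a small neighborhood of $C(s^Q)x$.
\end{enumerate}
\end{thm}

In a pure splitting, $s^ks_E^{-k}p(E)=p(s^kE)$. So (B) has the following special case.
\begin{enumerate}
\item[(B$'$)] If $p(E)$ is near $p(E')$, and $p(s^kE)$ is near $p(s^kE')$ for some $k\geqslant k_0$, then $s_E^Q=s_{E'}^Q$.
\end{enumerate}

{\it Proof of Theorem \ref{three}.} We use induction on $n$. For $n=1$ take $Q=2$. Then (A) holds because $s$ is an isometry, and (C) holds because $C(s^2)=F$. For (B), if $\varphi={\rm id}$, then $s_1^ks_2^{-k}=(s_1s_2^{-1})^k$, and otherwise $s_1^2=s_2^2$.

Let $n\geqslant2$. For bounded $a$, the statements for $\varphi^a$ and $Q$ imply those for $\varphi$ and any bounded multiple of $aQ$. To see this, take every $a$-th term in (A), and replace $k$ by the preceding multiple of $a$ in (B). So we may assume that $\varphi$ itself has a train track map as in Theorem \ref{model}. Let $Q$ be a common multiple of the constants for smaller ranks.

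\medskip
{\bf Proof of (A).} Put $\gamma_j=[hy_j,hz_j]$. By (P1), the path $\gamma_{j+1}$ differs from the tightened path $s\gamma_j$ by at most a small length $D$ at each end. In the isometric case, all $\gamma_j$ are therefore of small length.

In the expanding case, the number of illegal turns in $\gamma_j$ is small, since $k$ is small. The length $\ell_j$ of the longest legal subpath of $\gamma_j$ satisfies
\begin{equation}\label{grow}
\ell_{j+1}\geqslant\lambda\ell_j-2\kappa\lambda-2D.
\end{equation}
Once $\ell_j$ exceeds $(2\kappa\lambda+2D)/(\lambda-1)$, it increases. Since $\ell_k$ is small, all $\ell_j$ are small. So again all $\gamma_j$ are of small length.

Fix $i$ and a nontrivial vertex $v$, and let $u$ be an element of height one fixing $v$. Translate the pair $(y_j,z_j)$ by $u^{j-i}s^{i-j}\in F$. The new sequences satisfy the hypothesis with $u$ in place of $s$, and the $i$-th pair is unchanged. Passing to $A_v$, we see that $\delta_v(y_i,z_i)$ is small. Now (P2) gives (A).

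\medskip
{\bf Proof of (B), isometric case.} Put $b=s_1^ks_2^{-k}\in F$ and $E=E_{y_1}$. The edges $E$, $s_1E$, $s_2E$, $bE$, $bs_2E$ are placed near $y_1$. By (P1), they are near each other, and every edge in their hull $H$ is placed near $y_1$.

Thus $s_1^{-k}E$ is near $s_2^{-k}E$. For $k_0$ large enough, $s_1$ and $s_2$ have the same translation length in $S$. If it is positive, their axes share a segment longer than this length, with the same direction. Then $s_1^{-1}s_2\in F$ fixes an edge, so $s_1=s_2$.

Otherwise $s_i$ fixes a vertex $v_i$ in the hull of $E$ and $s_iE$. Let $E_1,\dots,E_r$ be the edges of $[v_1,v_2]$. This path and its image $s_1^k[v_1,v_2]=[v_1,bv_2]$ lie in $H$. Consider the list
$$(s_1,y_1),\ (s_{E_1},p(E_1)),\ \dots,\ (s_{E_r},p(E_r)),\ (s_2,y_2).$$
For each term $(u,z)$, the point $z$ is almost fixed by $u$, and both $z$ and $s_1^ku^{-k}z$ are near $y_1$. So any two consecutive terms $(u,z)$, $(u',z')$ satisfy the hypothesis of (B). Moreover, $u$ and $u'$ fix a common vertex $v$. If $v$ is trivial, then $u=u'$. Otherwise, passing to $A_v$ gives $u^Q=u'^{\,Q}$. Hence $s_1^Q=s_2^Q$.

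\medskip
{\bf Proof of (B), expanding case.} Put $o=h(y_1)$, $q_i=q_{s_i}$ and $b=s_1^ks_2^{-k}$. The points $s_1o$, $s_2o$ and $bo$ are near $o$. Since $d(\pi o,s_i\pi o)\geqslant(\lambda-1)d(\pi o,q_i)$, both $q_i$ are near $\pi o$. Hence
$$\lambda^kd(q_1,q_2)=d(q_1,s_1^kq_2)=d(q_1,bq_2)$$
is small. The element $g=s_1s_2^{-1}$ almost fixes $y_1$, and it moves $q_2$ by at most $(1+\lambda)d(q_1,q_2)$. For a suitable small $k_0$, Lemma \ref{gap} shows that $g$ lies in the stabilizer $V$ of $q_2$ in $F$.

The group $V$ has rank less than $n$ and is normalized by $s_2$. Suppose that $g\neq1$. By Lemma \ref{factor}, $g$ lies in a small free factor $V'$ of $V$ which is normalized by $s_2$. Then $s_1\in V's_2$, and passing to $V'$ gives $s_1^Q=s_2^Q$.

\medskip
{\bf Proof of (C), isometric case.} By (P1), the edges in the hull of $E_x$ and $sE_x$ are placed near $x$, and similarly for $y$.

Suppose that $s$ is elliptic. It fixes vertices $v$ and $v'$ in these two hulls. Let $E_1,\dots,E_r$ be the edges of $[v,v']$. All points of the sequence
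$$x,\ p(E_1),\ \dots,\ p(E_r),\ y$$
are almost fixed by $s$. Any two consecutive ones are near a common tree $Y_u$ with $su=u$. If $u$ is trivial, they are near each other. Otherwise, passing to $A_u$ shows that the segment between them is near the $C(s^Q)$-orbit of the first.

Two edges which are fixed by $s$ and lie in one $F$-orbit differ by an element of $C(s)$. So the points $p(E_i)$ lie in boundedly many $C(s)$-orbits. Lemma \ref{chain} gives (C).

Suppose that $s$ is hyperbolic. Each of the two hulls contains a fundamental domain of its axis. So there is an edge $E$ of the axis placed near $x$, with $s^kE$ placed near $y$ for some $k$. Since (C) is symmetric in $x$ and $y$, we may assume $k\geqslant0$. The points $p(s^jE)$ and $p(s^{j+1}E)$ are near each other for $j=0$ and $j=k$.

If $k<k_0$, then (A) shows that this holds for all $0\leqslant j\leqslant k$, so $x$ is near $y$. If $k\geqslant k_0$, then (B$'$) gives
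$$s_E^Q=s_{sE}^Q=s\,s_E^Q\,s^{-1}.$$
So $g=s^Qs_E^{-Q}$ lies in $C(s)$, and $s^{iQ}E=g^iE$ for all $i$. Consecutive points $g^ip(E)$ are near each other, and one of them is near $y$. Hence $[x,y]$ lies in a small neighborhood of $\langle g\rangle x$.

\medskip
{\bf Proof of (C), expanding case.} Put $q=q_s$, and let $V$ be its stabilizer in $F$. The path $\gamma=[hx,hy]$ differs from the tightened path $s\gamma$ by at most a small length $D$ at each end. By (\ref{grow}), its legal subpaths have length at most some small $L$. Take $K_1$, $P$ and $\eta$ from Lemma \ref{nielsen} for the length $2L$, and put $\Sigma=P\cap\pi^{-1}(q)$.

\smallskip
{\it Claim 1. For $o\in\gamma$, the point $so$ is near $o$.}

The point $so$ is near its projection $o'$ to $\gamma$. The number of illegal turns in $[hx,o']$ exceeds that in $[hx,o]$ by at most $D+2$, and the same holds at the other end of $\gamma$. So $[o,o']$ has a small number of illegal turns, and hence small length.

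\smallskip
{\it Claim 2. There is a small $K'$ such that, if $o\in P$ and $o,so,\dots,s^{K'}o\in\gamma$, then $o\in\Sigma$.}

The endpoints of $\pi\gamma$ are almost fixed by $s$, so they are near $q$. Hence all of $\pi\gamma$ is near $q$, and $\lambda^{K'}d(\pi o,q)$ has a small bound independent of $K'$. Take $K'\geqslant K_1$, and choose $1\leqslant r\leqslant K_1$ and $g\in F$ with $s^ro=go$. By Claim 1, $go$ is near $o$. Also
$$d(q,gq)\leqslant(1+\lambda^r)\,d(\pi o,q).$$
For a suitable small $K'$, Lemma \ref{gap} gives $gq=q$. The homothety $g^{-1}s^r$ then fixes both $q$ and $\pi o$, so they coincide.

\smallskip
{\it Claim 3. All but a small number of the illegal turns of $\gamma$ are near $\Sigma\cap\gamma$.}

Let $\sigma_1,\dots,\sigma_r$ be the maximal legal subpaths of $\gamma$. The tightened path $s\gamma$ is a concatenation of possibly empty subpaths of $s\sigma_1,\dots,s\sigma_r$. If the subpaths coming from $\sigma_a$ and $\sigma_{a+1}$ are exactly $\sigma_b$ and $\sigma_{b+1}$, call the $b$-th illegal turn the {\it successor} of the $a$-th. This is an injective partial map.

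There are at most $r-1$ junctions in the concatenation. All but at most $2D+2$ of the $r-1$ illegal turns of $\gamma$ are among them. So all but $O(D+1)$ illegal turns are successors, and all but $O(D+1)$ have one.

Choose a small $K\geqslant K_1+K'$ with $(2L+\kappa)\lambda^{K_1+K'-K}<\eta$. All but a small number of illegal turns are $K_1$-th successors of turns which have $K$ consecutive successors. For a turn of the latter kind, choose points $z,z'$ in the adjacent legal subpaths whose first $K$ images stay in the interiors of the corresponding subpaths.

Lemma \ref{nielsen}(b) gives $o\in P$ such that $s^jo$ is at distance less than $\eta$ from $s^{K_1+j}z\in\gamma$ for $0\leqslant j\leqslant K'$. Since $\gamma$ is an edge path, Lemma \ref{nielsen}(a) shows that these points $s^jo$ lie on $\gamma$. By Claim 2, $o\in\Sigma\cap\gamma$. It lies within $L+1$ of the $K_1$-th successor.

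\smallskip
{\it Claim 4. If $v\notin\Sigma$ is a nontrivial vertex, then $\delta_v(x,y)$ is small.}

No vertex $s^jv$, $j\in\mathbb Z$, lies in $\Sigma$. By Claim 2, there are $j_1\leqslant0\leqslant j_2$ with $|j_i|\leqslant K'$ and $s^{j_i}v\notin\gamma$. Consider the projections of $x$ and $y$ to the trees $T_{A_{s^jv}}$ for $j_1\leqslant j\leqslant j_2$. By Lemma \ref{coarse} and (P2), they satisfy the hypothesis of (A). The claim follows.

\smallskip
Two points of $\Sigma$ in one $F$-orbit differ by an element of $V$. Also $A_v\leqslant V$ for each vertex $v\in\Sigma$. Let $Z\subseteq T^0$ consist of the vertices of the trees $Y_v$ with $v\in\Sigma$, and of the points $p(E)$ for the edges $E$ whose interior meets $\Sigma$. Then $Z$ is the union of a small number of $V$-orbits.

By Claim 3, every point of $\gamma$ is near $\Sigma\cap\gamma$ or near $hx$. By Claim 4, the path in (P2) therefore lies in a small neighborhood of $Z\cup\{x\}$. By Lemma \ref{chain}, $[x,y]$ lies in a small neighborhood of $Vx$.

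By Lemma \ref{factor}, it lies in a small neighborhood of $V'x$, where $V'$ is normalized by $s$ and has rank less than $n$. If $V'=1$, we are done. Otherwise $V'$ is small, and $x$ and $y$ are near $T_{V'}$. Passing to $V'$ gives (C). \hfill$\Box$

\section{The size of the fixed point subgroup}

\begin{lem}\label{finite}
If $\varphi$ has bounded order, then $\Fix(\varphi)$ is generated by words of small length.
\end{lem}

{\it Proof.} A {\it half-tree} is the vertex set of a component of the complement of an open edge of $T$. Call $z\in T^0$ {\it balanced} if $U'\cap\varphi(U)\neq\varnothing$ for all half-trees $U,U'$ containing $z$.

We first show that the balanced vertices lie in a small number of $\Fix(\varphi)$-orbits. The orbit of $z$ is determined by $\mu=\varphi(z)^{-1}z$. If $z$ is balanced, then every half-tree containing $\mu$ meets the $\varphi$-image of every half-tree containing $1$.

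Let $\Omega$ be the set of all $u\in F$ such that $[\varphi^{-1}(u),\varphi^{-1}(ux)]$ contains $1$ for some $x\in X^{\pm1}$. Then $\varphi^{-1}(u)^{-1}$ is a prefix of $\varphi^{-1}(x)$. So $\Omega$ consists of a small number of words of small length. If $\mu$ lies outside the hull of $\Omega$, some half-tree $U'$ contains $\mu$ and misses $\Omega$. Then $\varphi^{-1}(U')$ lies in one component of $T\setminus\{1\}$, so it misses a half-tree containing $1$. This is a contradiction. Hence $\mu$ lies in the hull of $\Omega$, which is small.

Now let $g\in\Fix(\varphi)$ and $z\in[1,g]$. Project the $\varphi$-orbit $O$ of $z$ to $[1,g]$, and let $z_0$ be the projection closest to $1$. A half-tree containing $z_0$ has at least one of the following properties:
\begin{enumerate}
\item[-] it contains $1$ and $g$;
\item[-] it contains $1$ and a point of $O$;
\item[-] it contains $g$ and all of $O$.
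\end{enumerate}
These properties are preserved by $\varphi$, and any two sets with such properties meet. So $z_0$ is balanced.

The map $z\mapsto z_0$ fixes $1$ and $g$ and has a small Lipschitz constant. So every vertex of $[1,g]$ is near a balanced vertex. By Lemma \ref{chain}, $[1,g]$ lies in a small neighborhood of $\Fix(\varphi)$. Hence $g$ is a product of fixed words of small length. \hfill$\Box$

\medskip
{\it Proof of the bound in Theorem \ref{main}.} The group $V=C(t^Q)=\Fix(\varphi^Q)$ has rank at most $n$ by \cite{BH}, and $t$ normalizes it. For $g\in\Fix(\varphi)$, both $1$ and $g$ are fixed by $t$. By Theorem \ref{three}(C), the segment $[1,g]$ lies in a small neighborhood of $V$, uniformly in $g$.

By Lemma \ref{factor}, $\Fix(\varphi)$ lies in a $\varphi$-invariant free factor $V'$ of $V$ with a small based Stallings graph. So $V'$ has a basis of words of small length in which $\varphi|_{V'}$ has small norm. The order of $\varphi|_{V'}$ divides $Q$. By Lemma \ref{finite}, $\Fix(\varphi)$ is generated by words of small length. Its based Stallings graph thus has small radius and rank at most $n$. So it has a small number of edges. \hfill$\Box$

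\medskip
{\it Proof of Theorem \ref{lower}.} Define $\theta\in{\rm Aut}\,F(a,b)$ by $\theta(a)=a^Nb$ and $\theta(b)=a$. Both $\theta$ and $\theta^{-1}$ have norm $N+1$. Write $F_{4k}$ as the free product of the groups $F(a_i,b_i)$, $i\in\mathbb Z/2k$. Let $\alpha$ map the $i$-th factor to the next one by $\theta$ for $0\leqslant i<k$, and by $\theta^{-1}$ for $k\leqslant i<2k$. Then $\alpha^{2k}={\rm id}$. Put
$$\varphi(g)=a_0\alpha(g)a_0^{-1},\qquad w=a_0\,\alpha(a_0)\cdots\alpha^{2k-1}(a_0).$$
Then $\|\varphi\|\leqslant N+3$ and $\varphi(w)=w$, and $\varphi^{2k}$ is conjugation by $w$. The word $w$ has exactly one syllable in each factor, so it is not a proper power. Hence $\Fix(\varphi)=\langle w\rangle$. Finally, $|w|\geqslant|\theta^k(a)|\geqslant N^k$. \hfill$\Box$

\section{The algorithm and its applications}

{\it Proof of the algorithmic part of Theorem \ref{main}.} Let $D_\varphi$ be the graph of Goldstein and Turner \cite{GT}. Its vertices are the reduced words. For each vertex $\mu$ and each $x\in X^{\pm1}$, it has an edge labelled $x$ from $\mu$ to $x^{-1}\mu\varphi(x)$. The path with label $g$ starting at $1$ ends at $g^{-1}\varphi(g)$. So the core of the component of $1$, based at $1$, is the Stallings graph $\Delta$ of $\Fix(\varphi)$.

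At each $\mu\neq1$, the edge labelled by the first letter of $\mu$ is called {\it preferred}. An edge is {\it repelling} if it is preferred at neither end. For a repelling edge from $\mu$ to $\mu'$ with label $x$, the expression $\varphi(x)=\mu^{-1}x\mu'$ is reduced. So there are at most $n\|\varphi\|$ repelling edges, and they can be read from the input.

Put $R=(2\|\varphi\|)^{c(n)}$. The algorithm has three steps.
\begin{enumerate}
\item[(1)] List the repelling edges.
\item[(2)] From each of their endpoints, follow preferred edges for $R$ steps, or until the vertex $1$ is reached.
\item[(3)] In the union of all these edges and the vertex $1$, take the based core of the component of $1$. Output the basis given by a maximal tree.
\end{enumerate}
Each move in (2) changes the length of the current word by at most $\|\varphi\|+1$. So the running time is polynomial in $\|\varphi\|$.

It remains to check that every non-repelling edge $e$ of $\Delta$ is found. Choose a reduced loop at $1$ which crosses $e$ in a preferred direction, and walk back along it from $e$. An edge which precedes a preferred edge is not preferred at its terminal vertex. So it is repelling, or it is preferred at its initial vertex. The first edge of the loop is not preferred at $1$, so we reach a repelling edge. Thus $e$ is reached from an endpoint of a repelling edge along preferred edges of $\Delta$. Since $\Delta$ has at most $R$ edges, this takes at most $R$ steps. \hfill$\Box$

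\medskip
{\it Proof of Corollary \ref{appl}.} (1) Following \cite{BMMV}, define an automorphism $\psi$ of $F*\langle z\rangle$ by
$$\psi(x)=v\varphi(x)v^{-1}\quad(x\in F),\qquad\psi(z)=vu^{-1}zuv^{-1}.$$
For $g\in F$, it fixes $g^{-1}zg$ if and only if $v=g^{-1}u\varphi(g)$. Compute the Stallings graph of $\Fix(\psi)$. Then look for a loop labelled $z$ which can be reached from the base vertex without crossing a $z$-edge.

(2) The group $F\rtimes_\varphi\mathbb Z$ is hyperbolic relative to finitely many mapping tori of polynomially growing automorphisms \cite{Gh,DL}. By Bumagin \cite{Bu}, a relatively hyperbolic group has a polynomial time conjugacy problem if its peripheral subgroups do. So, as observed in \cite{BRS}, we may assume that $\|\varphi^k\|$ is bounded by a polynomial in $|k|$. In polynomial time we rewrite the two input words as $at^k$ and $bt^{k'}$ with $a,b\in F$. We may assume $k=k'$.

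If $k\neq0$, they are conjugate if and only if $b=g^{-1}\varphi^r(a)\varphi^k(g)$ for some $g\in F$ and $0\leqslant r<|k|$. Since (1) is uniform in the automorphism, this can be tested in polynomial time.

If $k=0$, we must decide whether some $\varphi^j(a)$ is conjugate to $b$ in $F$. Take $N\geqslant|a|+|b|$. We claim that if this holds for a $j$ with $|j|$ above a small bound, then the conjugacy class of $a$ is $\varphi$-periodic with bounded period. It then suffices to test the small values of $|j|$.

We prove the claim by induction on the rank, rank one being clear. By symmetry, let $j>0$. We may pass to a bounded power of $\varphi$ and use Theorem \ref{model}. Polynomial growth excludes the expanding case. If $a$ is elliptic in $S$, pass to a vertex group.

Otherwise, consecutive edges of the axis of $a$ are placed near each other, since $\widehat S\to T$ is a small quasi-isometry. The same holds for $\varphi^j(a)$, which is conjugate to $b$. By (B$'$), the element $s_E^Q$ is the same for all edges $E$ of the axis of $a$. Since $s_{aE}=as_Ea^{-1}$, it commutes with $a$. So $\varphi^Q(a)$ is conjugate to $a$. \hfill$\Box$

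\end{document}
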